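\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\H{{\mathbb H}}\def\E{{\mathbb E}}\def\O{{\mathcal O}}\def\SL{{\rm SL}_2}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}\def\fd{{\mathfrak d}}\def\fe{{\mathfrak e}}
\def\ff{{\mathfrak f}}\def\fn{{\mathfrak n}}\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}
\def\fr{{\mathfrak r}}\def\fs{{\mathfrak s}}
\def\a{\alpha}\def\g{\gamma}\def\e{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\modsym}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Poincar\'e pairing, Bianchi manifolds]{The distribution of the Poincar\'e pairing at a single denominator for Bianchi manifolds}
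\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\O$ be the ring of integers of an imaginary quadratic field. We integrate a non-zero real cohomology class of a congruence subgroup of $\SL(\O)$ along the geodesics from $a/c$ to $\infty$, with $c$ fixed and $a$ varying. We prove that the normalized values become Gaussian as $|c|\to\infty$, with no average over $c$ and no condition on its factorization. The main tool is a bilinear estimate for inverses modulo an arbitrary ideal of an arbitrary number field.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be an imaginary quadratic field with ring of integers $\O$. Let $N\ge3$ be an integer, let $\Gamma(N)\subset\SL(\O)$ be the principal congruence subgroup, and put $M=\Gamma(N)\backslash\H^3$. Every class in $H^1(M,\R)$ contains a unique harmonic form $\a$ which, in the $j$th cusp, is a constant form $\ell_j$ on the cusp torus $\mathbb T_j$ plus an exponentially small error (see Section 4). We call $\a$ \emph{cuspidal} if all $\ell_j$ vanish. Integration along vertical geodesics gives the pairing
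$$\modsym{r}{\a}=\int_r^\infty\a,\qquad r\in K/N\O .$$
These numbers are the modular symbols of $\a$, and we ask how they are distributed. Every congruence subgroup contains some $\Gamma(N)$, so all levels are included.

For hyperbolic surfaces Petridis and Risager found a Gaussian law for the pairing, both for closed geodesics ordered by length \cite{PR2} and for cusps ordered by size \cite{PR1,PR3}. For hyperbolic $3$-manifolds a Gaussian law for cuspidal classes is due to Constantinescu \cite{Co}; see also \cite{KLL}. Bordignon and Minelli \cite{BM} proved one for Sczech's elliptic Dedekind sums, which come from a non-cuspidal class. All these theorems average over lengths or denominators. Twisted $L$-values, however, are built from the symbols with \emph{one} denominator, and over $\Q$ Mazur and Rubin \cite{MR} conjectured that no average is needed. This has just been proved in \cite{FD}, and classical Dedekind sums with a fixed denominator are treated in \cite{FD2}. We remove the average in dimension three, for every $K$, every level and every class.

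Put $B(\a)=\sum_j\int_{\mathbb T_j}|\ell_j|^2$, which does not depend on the scaling of the flat metrics, and
$$V(T)=\begin{cases}\dfrac{\norm\a_2^2}{\vol(M)}\,T&\text{if $\a$ is cuspidal,}\\[3mm]
\dfrac{B(\a)}{2\vol(M)}\,T\log T&\text{otherwise.}\end{cases}$$

\begin{theorem}\label{main}
Let $\a\ne0$. For $c\in\O$ put $L=\log|c|^2$ and $A_c=\{a\bmod Nc\mid (a,c)=1\}$. Then for all $s_1<s_2$
$$\frac{\#\{a\in A_c\mid \modsym{a/c}{\a}/\sqrt{V(L)}\in[s_1,s_2]\}}{\#A_c}\longrightarrow\frac1{\sqrt{2\pi}}\int_{s_1}^{s_2}e^{-t^2/2}\,dt$$
as $|c|\to\infty$. If $\a$ is cuspidal, all moments converge as well.
\end{theorem}

Here $L$ is the distance between the standard horoballs at $\infty$ and $a/c$. For the proof we cut the geodesic in the middle. One half is governed by $a/c$ and the other by $d/c$, where $ad\equiv1\bmod c$. Each half is Gaussian by a martingale argument. Their independence comes from the next theorem.

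In it $K$ may be any number field, of degree $n$. We identify $\O$ with $\Z^n$, so that a function on $\O/\fq$ is a combination of characters $x\mapsto e^{2\pi i\xi\cdot x}$ with \emph{frequencies} $\xi\in(\R/\Z)^n$. We write $\norm\xi$ for the largest distance of a coordinate of $\xi$ to $\Z$, and $|\fq|=\#\O/\fq$.

\begin{theorem}\label{inverses}
Fix a number field $K$, an integer $N\ge1$, and $\e,\theta\in(0,1)$. Let $\fq$ be any non-zero ideal, $X=|\fq|$ and $\omega\in(\O/\fq)^\times$. Suppose that all frequencies of $f,g:\O/\fq\to\C$ satisfy $\norm{N\xi}\le X^{-\e}$, and let $f_0,g_0$ be the parts with $N\xi=0$. Then
$$\sum_{\omega xy\equiv1\bmod\fq}\big(f(x)g(y)-f_0(x)g_0(y)\big)\ll e^{-(\log X)^\theta}\norm f_{\ell^2}\norm g_{\ell^2},$$
uniformly in $\fq$ and $\omega$.
\end{theorem}

For prime ideals we use the theorem of Bourgain and Gamburd. To reach products and powers of large primes, we show that one large singular value of a certain operator forces many others, by means of the diagonal torus. Small primes are then added by the multiplicity argument of Sarnak and Xue \cite{SX}.

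\begin{remark}
Expansion in $\SL(\mathbb F_p)$ was applied to modular hyperbolas by Shkredov \cite{Sh}, and to the two halves of a continued fraction by Moshchevitin, Murphy and Shkredov \cite{MMS}. Decorrelation of inverses is also the basis of \cite{FD}. Such applications need generating sets that grow with the modulus. For $\SL(\Z/q\Z)$ with arbitrary $q$ Zhang \cite{Zh} has an expansion theory of this kind, strong enough to give Zaremba's conjecture. We know of no version for general ideals in number fields. The torus argument replaces it here, at the price of saving slightly less than a power of $X$.
\end{remark}

\begin{remark}
The use of Brownian motion to study the winding of geodesics goes back to Guivarc'h and Le Jan \cite{GL}, and for cusped $3$-manifolds to Franchi \cite{Fr}. Section 4 adapts this idea to horospheres.
\end{remark}

\section{The averaging operators}
In Sections 2 and 3 the notation is that of Theorem \ref{inverses}, $X$ is large, and all ideals divide $\fq$. Put $G_\fa=\SL(\O/\fa)$ and
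$$u^+(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad u^-(x)=\begin{pmatrix}1&0\\\omega x&1\end{pmatrix}.$$
The \emph{level} of an irreducible representation of $G_\fq$ is the ideal $\fa$ of least norm such that it factors through $G_\fa$.

Let $\pi$ be a finite-dimensional unitary representation of $G_\fq$. It is the orthogonal sum of the eigenspaces of $u^+(\O)$, indexed by frequencies $\xi$, and likewise for $u^-(\O)$. For an integer $d\ge1$ and $1\le H\le\infty$ let $P^\pm_{d,H}$ be the projection onto the $u^\pm$-eigenspaces with $\norm{d\xi}\le1/H$. We want to bound
$$\nu_\pi(d,H)=\norm{P^+_{d,H}P^-_{d,H}}.$$

For an integer $R\ge1$ let $\mu^\pm$ be the law of $u^\pm(d(x-x'))$, with $x,x'$ independent and uniform in $\{1,\dots,R\}^n$. Put $A^\pm=A^\pm_{d,R}=\pi(\mu^\pm)$. On the eigenspace of frequency $\xi$ this operator is a product of normalized Fej\'er kernels evaluated at $d\xi$. So $0\le A^\pm\le1$. The eigenvalue is at least $1/2$ if $\norm{d\xi}\le1/(CR)$, where $C=C(n)$, and is at most $(H/R)^2$ if $\norm{d\xi}>1/H$. Hence
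\begin{align}
\norm{A^+A^-}&\le\nu_\pi(d,H)+2(H/R)^2,\label{up}\\
\nu_\pi(d,H)&\le4\norm{A^+A^-}\qquad\text{if }H\ge CR.\label{down}
\end{align}
If $\g_k$ is a random element with law $(\mu^+*\mu^-)^{*k}$, then
\begin{equation}\label{trace}
\E\tr\pi(\g_k)=\tr(A^+A^-)^k=\sum_is_i^{2k}\ge\norm{A^+A^-}^{2k},
\end{equation}
where the $s_i$ are the singular values of $(A^+)^{1/2}(A^-)^{1/2}$. For $H\ge CR$ the projection $P^\pm_{d,H}$ is $(A^\pm)^{1/2}$ times a commuting operator of norm at most $\sqrt2$. Comparing singular values, we get
\begin{equation}\label{sharp}
\tr(P^+_{d,H}P^-_{d,H}P^+_{d,H})^k\le4^k\tr(A^+A^-)^k\qquad\text{if }H\ge CR.
\end{equation}

\begin{lemma}\label{dimension}
If $\pi$ is irreducible of level $\fa$, then $\dim\pi\gg|\fa|^{1/3}$ and $\nu_\pi(d,\infty)\ll_d|\fa|^{-1/20}$.
\end{lemma}
\begin{proof}
Let $\fb$ be the largest ideal for which $u^+(\fb)$ acts trivially. The kernel of $\pi$ is normal, so it contains $u^-(\fb)$ too. Over a local ring these two groups generate everything if $\fb=(1)$. Otherwise they generate a group containing the principal congruence subgroup of level $\fb^2$, since with $s=1+xy$
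$$\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}=\begin{pmatrix}1&0\\y/s&1\end{pmatrix}\begin{pmatrix}s&0\\0&1/s\end{pmatrix}\begin{pmatrix}1&x/s\\0&1\end{pmatrix}.$$
Thus $\fa\mid\fb^2$. As $\pi$ is a tensor product of local representations, its restriction to $u^+(\O)$ contains a primitive character $\psi$ of $\O/\fb$. Conjugating by diagonal matrices, we see that it contains all the characters $x\mapsto\psi(s^2x)$ with $s$ a unit. There are $\gg|\fb|^{2/3}$ of these, which gives the first claim.

Next, $P^+_{d,\infty}P^-_{d,\infty}P^+_{d,\infty}=\pi(\mu_d)$, where $\mu_d$ is the law of $u^+(dx)u^-(dy)u^+(dz)$ for $x,y,z$ uniform modulo $\fa$. We have $\mu_d\le d^{3n}\mu_1$. For $d=1$ the product determines $y$, its upper left entry leaves at most $|(y)+\fa|$ choices for $x$, and then $z$ is determined. So $\sum_\g\mu_1(\g)^2\le\tau(\fa)|\fa|^{-3}$, where $\tau$ counts divisors. Plancherel's formula gives $\nu_\pi(d,\infty)^4\dim\pi\ll_d\tau(\fa)$.
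\end{proof}

Let $\Fix_\fa(\g)$ be the number of fixed points of $\g$ on $\mathbb P^1(\O/\fa)$, and let $\kappa_\fa(\g)$ be the number of its fixed vectors in $(\O/\fa)^2$.

\begin{lemma}\label{fixed}
Let $\ff=\fa\fb$ be prime to $2$, with $w$ distinct prime factors. We do not require $\fa$ and $\fb$ to be coprime. For $\g\in G_\ff$ we have
$$\Fix_\ff(\g)\le2^{w}\sum_z\big(\kappa_\fa(z\g)+\kappa_\fb(z\g)\big),$$
where $z$ runs over the $2^w$ scalar matrices in $G_\ff$.
\end{lemma}
\begin{proof}
Let $\fp^e\parallel\ff$, put $q=|\fp|$, and lift $\g$ to $\SL(\O_\fp)$. After a change of sign $\tr\g+2$ is a unit. We claim that then $\Fix_{\fp^e}(\g)\le2\kappa_{\fp^e}(\g)^{1/2}$.

This is clear if $\g\equiv1\bmod\fp^e$. Otherwise write $\g=1+\varpi^jY$, where $\varpi$ is a uniformizer, $j<e$ and $Y\not\equiv0\bmod\fp$. Let $l$ be the valuation of $\det Y$. The Smith normal form gives
$$\kappa_{\fp^e}(\g)=q^{2j+\min(l,e-j)}.$$
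The fixed points are the solutions of $\det(x,Yx)\equiv0\bmod\fp^{e-j}$. This binary quadratic form has discriminant
$$\varpi^{-2j}\big((\tr\g)^2-4\big)=-(\tr\g+2)\det Y,$$
of valuation $l$. The form is non-zero modulo $\fp$: otherwise $Y$ would be a non-zero scalar modulo $\fp$, so $l=0$, while the discriminant would vanish modulo $\fp$. It is therefore equivalent to a unit times $x_1^2-\Delta x_2^2$ with $\Delta$ of valuation $l$. So it has at most $2q^{\min(l,e-j)/2}$ projective zeros modulo $\fp^{e-j}$. Each has $q^j$ lifts, and the claim follows.

Multiplying over $\fp$, we find $z$ with $\Fix_\ff(\g)\le2^w\kappa_\ff(z\g)^{1/2}$. The Smith normal form also shows that $\kappa_{\fa\fb}\le\kappa_\fa\kappa_\fb$, whence $\kappa_\ff^{1/2}\le\kappa_\fa+\kappa_\fb$.
\end{proof}

\section{Modular inverses}
Put $\eta=\e/(1000n)$. Write $\fq=\fs\fr$, where the prime factors of $\fs$ lie over rational primes $p\le X^\eta$, and those of $\fr$ over primes $p>X^\eta$. Then $\fr$ has at most $1/\eta$ prime factors, counted with multiplicity. Let $W_\ff$ be the set of primitive vectors in $(\O/\ff)^2$. The group $G_\ff$ acts transitively on it. Let $\sigma_\ff$ be the representation on the functions on $W_\ff$ of mean zero.

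We call a quantity \emph{very small} if for every $\theta<1$ it is $O(e^{-(\log X)^\theta})$, with a constant depending only on $K$, $N$ and the fixed exponents. We shall take
\begin{equation}\label{k}
k=\lceil(\log X)^{\iota}\rceil,
\end{equation}
with $\iota>0$ fixed but arbitrary. The $k$th power of a very small quantity is then at most $X^{-20}$ for large $X$.

We quote the following theorem.
\begin{quote}
(BG) For every $b>0$ there is an integer $j$ with this property. Let $\mathbb F$ be a sufficiently large finite field. Let $\mu$ be a symmetric probability measure on $\SL(\mathbb F)$ which gives mass at most $|\mathbb F|^{-b}$ to every left coset of every proper subgroup. Then $\mu^{*j}\le2/|\SL(\mathbb F)|$ everywhere.
\end{quote}
This is the result of Bourgain and Gamburd's argument \cite{BG}, applied with the product theorem of Helfgott \cite{He} as extended to all finite fields in \cite{BGT,PS}. See \cite{Ta,Va}.

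\begin{lemma}\label{rough}
Fix $\delta>0$. Then $\nu_{\sigma_\ff}(d,X^\delta)$ is very small, uniformly for $\ff\mid\fr$ and for all $d$ prime to $|\fr|$.
\end{lemma}
\begin{proof}
We use induction on the number of prime factors of $\ff$, counted with multiplicity, for all $\delta$ at once. There are boundedly many steps.

\emph{Prime ideals.} Let $\ff=\fp$ lie over $p$, and take $R=\lfloor X^{\delta/2}\rfloor$. The preimage in $\O$ of a proper additive subgroup of $\O/\fp$ contains $p\O$ and omits a basis vector. So $\mu^\pm$ gives mass at most $1/R+1/p$ to each coset of a proper subgroup of $u^\pm(\O/\fp)$.

The symmetric measure $\mu=\mu^+*\mu^-*\mu^+$ obeys the same bound on the left cosets of any proper subgroup $S\subset G_\fp$. Indeed, if $S$ does not contain $u^+(\O)$, we condition on the first two factors. If it does, the third factor is irrelevant, $S$ does not contain $u^-(\O)$, and we condition on the first factor. Now (BG) and Plancherel's formula give $\norm{\pi(\mu)}^{2j}\dim\pi\le2$ for irreducible $\pi$. As $\norm{A^+A^-}^2\le\norm{\pi(\mu)}$, Lemma \ref{dimension} and \eqref{down} settle this case.

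\emph{A bound for the trace.} Let $\ff=\fa\fb$, where $\fa,\fb$ are proper divisors. Let $m$ be any positive integer prime to $X$. We use the operators $A^\pm_{dm^2,R}$ with $R=\lfloor X^{\delta/4}\rfloor$. By the induction hypothesis and \eqref{up} with $H=X^{\delta/8}$, the norm of $A^+A^-$ is very small on $\sigma_\fd$ for each proper divisor $\fd$ of $\ff$. The set $(\O/\fa)^2$ is a disjoint union of copies of the $W_\fd$, one for each $\fd\mid\fa$. Hence $\E\,\kappa_\fa(z\g_k)\ll1$, and likewise for $\fb$. Lemma \ref{fixed} gives $\E\Fix_\ff(\g_k)\ll1$.

The functions on $W_\ff$ split into the spaces $I_\chi$ on which $(\O/\ff)^\times$ acts by a character $\chi$. Each $I_\chi$ is a monomial representation with basis indexed by $\mathbb P^1(\O/\ff)$, so its character is bounded by $\Fix_\ff$. Put $\widetilde P^\pm=P^\pm_{dm^2,X^{\delta/2}}$. By \eqref{trace} and \eqref{sharp},
\begin{equation}\label{few}
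\tr_{I_\chi}(\widetilde P^+\widetilde P^-\widetilde P^+)^k\ll4^k,
\end{equation}
uniformly in $m$.

\emph{One singular value gives many.} On $I_\chi$ write $P^\pm=P^\pm_{d,X^\delta}=P_0^\pm+P_1^\pm$, where $P_0^\pm$ belongs to the frequency zero. Let $\lambda=\norm{P_1^+P^-}$, which we may assume positive. Choose a unit vector $v$ in the image of $P_1^+$ with $P_1^+P^-v=\lambda^2v$.

Each frequency $\xi$ of $v$ has $d\xi\ne0$, because $d$ is prime to $\ff$. So $d\xi$ is represented by $h_\xi/X$, where $h_\xi\in\Z^n$ is non-zero and has coordinates of size at most $X^{1-\delta}$. Only $O(\log X)$ primes divide $\gcd(h_\xi)$. At least $(\log X)^3$ primes below $(\log X)^4$ do not divide $X$. Let $m$ be the product of
$$r=\left\lfloor\frac{\delta\log X}{32\log\log X}\right\rfloor$$
of them, distinct and chosen at random. Then $m\le X^{\delta/8}$, and for each $\xi$ the probability that $m$ is prime to $\gcd(h_\xi)$ is $1-o(1)$. We can thus fix $m$ so that these frequencies carry a part $v'$ of $v$ with $\norm{v'}^2=\langle v',v\rangle\ge1/2$. Since $v$ is an eigenvector of the non-negative operator $P_1^+P^-P_1^+$,
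$$\norm{P^-v'}^2\ge\lambda^2|\langle v',v\rangle|^2\ge\lambda^2/4 .$$

For $t\mid m$ put $v_t=\operatorname{diag}(t^{-1},t)v'$. This matrix multiplies $u^+$-frequencies by $t^2$ and divides $u^-$-frequencies by $t^2$. As $m^4X^{-\delta}\le X^{-\delta/2}$, it maps the image of $P^\pm$ into that of $\widetilde P^\pm$. Therefore
$$\widetilde P^+v_t=v_t,\qquad\norm{\widetilde P^-v_t}^2\ge\lambda^2/4.$$
The $2^r$ vectors $v_t$ are pairwise orthogonal. For suppose that $t^2\xi=t'^2\xi'$, with $\xi,\xi'$ frequencies of $v'$. Then $t^2h_\xi\equiv t'^2h_{\xi'}\bmod X$. Both sides are $o(X)$, so they are equal, and comparing greatest common divisors gives $t=t'$.

By Jensen's inequality the trace in \eqref{few} is now at least $2^r(\lambda^2/4)^k$. Hence $\lambda^2\ll2^{-r/k}$. As $\iota$ in \eqref{k} is arbitrary, $\lambda$ is very small. By symmetry so is $\norm{P^+P_1^-}$.

Finally, $P_0^\pm=P^\pm_{1,\infty}$, and every constituent of $\sigma_\ff$ has level of norm greater than $X^\eta$. So $\norm{P_0^+P_0^-}\ll X^{-\eta/20}$ on $\sigma_\ff$ by Lemma \ref{dimension}. The three bounds together complete the induction.
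\end{proof}

\begin{lemma}\label{smooth}
Let $\pi=\rho\otimes\sigma$, where $\rho$ is an irreducible representation of $G_\fs$ of level $\fe$, and $\sigma$ is an irreducible constituent of $\ell^2(W_\fr)$. Suppose that $\sigma$ is non-trivial or that $|\fe|\ge X^\eta$. Then $\nu_\pi(N,X^\e)$ is very small.
\end{lemma}
\begin{proof}
Let $A^\pm=A^\pm_{N,R}$ with $R=\lfloor X^{\e/2}\rfloor$. By \eqref{down} it is enough to show that $\norm{A^+A^-}$ is very small on $\pi$.

First let $|\fe|\le X^{\e/10}$. We apply \eqref{up} with $H=X^{\e/4}$. We have $P^\pm_{N,H}\le P^\pm_{N|\fe|,X^{\e/8}}$. The larger projection acts on the factor $\sigma$ alone, since $|\fe|$ kills the frequencies of $\rho$. If $\sigma$ is non-trivial we conclude by Lemma \ref{rough}. If $\sigma$ is trivial, every frequency has $N\xi=0$ or $\norm{N\xi}\ge1/|\fe|$. Then $P^\pm_{N,H}=P^\pm_{N,\infty}$, and we conclude by Lemma \ref{dimension}.

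Now assume the bound for levels of norm at most $X^\beta$, where $\beta\ge\e/10$, and let $X^\beta<|\fe|\le X^{1.01\beta}$. There is $\fd\mid\fe$ with $X^{\beta-n\eta}\le|\fd|\le X^\beta$. Let $S(\fa)$ denote the trace of $(A^+A^-)^k$ on $\ell^2(G_\fa\times W_\fr)$. The constituents covered by our assumption contribute $O(1)$ to $S(\fd)$. The others have total dimension at most $\sum_{|\fa|<X^\eta}|G_\fa|$. Hence $S(\fd)\ll X^{4\eta}$.

An element which is trivial modulo $\fe$ is trivial modulo $\fd$, and permutation characters are non-negative. So \eqref{trace} gives
$$S(\fe)\le\frac{|G_\fe|}{|G_\fd|}S(\fd)\ll X^{0.03\beta+(3n+4)\eta}\le X^{0.13\beta}.$$
On the other hand $\pi$ occurs in $\ell^2(G_\fe\times W_\fr)$ at least $\dim\rho\gg X^{\beta/3}$ times, and all constituents have non-negative trace. Thus $\norm{A^+A^-}^{2k}\ll X^{-\beta/5}$ on $\pi$, and $\norm{A^+A^-}$ is very small. After boundedly many steps $\beta$ exceeds $1$.
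\end{proof}

\begin{proof}[Proof of Theorem \ref{inverses}]
Define functions on $\mathbb P^1(\O/\fq)$ by $f^+([x:1])=f(x)$ and $g^-([1:\omega y])=\overline{g(y)}$, extended by zero. Then
$$\sum_{\omega xy\equiv1}f(x)g(y)=\langle f^+,g^-\rangle .$$
The matrices $u^+$ and $u^-$ act on the two charts by translating $x$ and $y$. So $f^+$ and $g^-$ lie in the images of $P^+_{N,X^\e}$ and $P^-_{N,X^\e}$. The sum in the theorem equals
$$\langle(f-f_0)^+,g^-\rangle+\langle f_0^+,(g-g_0)^-\rangle.$$
In a constituent whose level has norm below $X^\eta$, every frequency has $N\xi=0$ or $\norm{N\xi}>X^{-\eta}$. Hence $(f-f_0)^+$ and $(g-g_0)^-$ are orthogonal to all such constituents. Lemma \ref{smooth} applies to the remaining ones, since $\ell^2(\mathbb P^1(\O/\fr))\subset\ell^2(W_\fr)$.
\end{proof}

\section{The harmonic form on a horosphere}
From now on $K$ is imaginary quadratic, and $\H^3=\{(x,y)\mid x\in\C,\ y>0\}$. The group $\Gamma(N)$ is torsion-free, and the stabilizer of $\infty$ consists of the translations by $N\O$. We write $O_P(1)$ for a tight family of random variables, and $o_P(1)$ for one that tends to zero in probability.

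We first construct $\a$. A given class contains a smooth closed form $\a_0$ equal to a constant form $\ell_j$ far out in each cusp. Its codifferential $d^*\a_0$ has compact support and mean zero. Since $0$ is an isolated simple eigenvalue of the Laplacian on $M$, there is $h\in L^2(M)$ with $d^*dh=d^*\a_0$. In each cusp $h$ is harmonic and square integrable. By its Fourier expansion it is constant up to an exponentially small error. We take $\a=\a_0-dh$. Uniqueness holds because bounded harmonic functions on $M$ are constant.

Put
$$F(x,y)=F_\a(x,y)=\int_{(x,y)}^{(x,\infty)}\a .$$
This function is $N\O$-periodic, and $dF=\ell_\infty-\a$, where $\ell_\infty$ is the constant form at $\infty$, regarded as a form on $\H^3$. So $F$ is harmonic.

Fix disjoint embedded cusp neighbourhoods, the one at $\infty$ lying in $\{y>1\}$. Let $\log Y$ be the distance to their complement. Then $|\a|\ll Y$ and $|dF|\ll Y+y$. If $y\le1$ and the point $P$ is within distance $r$ of $(x,y)$, it follows that
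\begin{equation}\label{lipschitz}
|F(P)-F(x,y)|\ll e^rY(x,y).
\end{equation}
A horoball of diameter $D>y$ meets the plane at height $y$ in a disc of area $\pi y(D-y)$. Replacing $D$ by $D/\Lambda$ divides this area by at least $\Lambda$. The horoballs are disjoint, so for $x$ uniform in $\C/N\O$
\begin{equation}\label{tight}
\operatorname{Prob}\big(Y(x,y)>\Lambda\big)\le1/\Lambda\qquad(y\le1,\ \Lambda\ge1).
\end{equation}

\begin{lemma}\label{half}
Let $x$ be uniform in $\C/N\O$ and let $0<\delta<1$. As $T\to\infty$, the variables
$$\frac{F(x,e^{-T})}{\sqrt{V(T)}}\qquad\text{and}\qquad\frac{F(x,e^{-T})-F(x,e^{-(1-\delta)T})}{\sqrt{V(T)}}$$
converge in law to centred Gaussians of variances $1$ and $\delta$.
\end{lemma}
\begin{proof}
Let $Z_t=(x_t,y_t)$ be Brownian motion on $\H^3$, with generator $\Delta/2$. We start it at $y_0=1$, with $x_0$ uniform in a fundamental domain for $N\O$. We first show that
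\begin{equation}\label{lln}
\frac1{V(t)}\int_0^t|\a|^2(Z_s)\,ds\to1\quad\text{in probability.}
\end{equation}
The law of $Z_1$ is absolutely continuous, so it suffices to prove this for the stationary motion on $M$. For cuspidal $\a$ it is the ergodic theorem.

Otherwise put $\Lambda^2=t\sqrt{\log t}$. The expected time spent in $\{Y>\Lambda/2\}$ up to time $t+1$ is $O(t/\Lambda^2)$. A path which reaches $\{Y\ge\Lambda\}$ stays in $\{Y>\Lambda/2\}$ for a unit of time with probability bounded below. So with probability $1-o(1)$ we may replace $|\a|^2$ by $|\a|^21_{Y\le\Lambda}$. In the $j$th cusp $|\a|^2$ equals $|\ell_j|^2y^2$ up to an exponentially small error, and the volume element is $y^{-3}dx\,dy$. The truncated function therefore has mean $B(\a)\log\Lambda/\vol(M)+O(1)$ and mean square $O(\Lambda^2)$. By the spectral gap its integral over $[0,t]$ has variance $O(t\Lambda^2)=o(V(t)^2)$. This proves \eqref{lln}.

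The process $\log y_t+t$ is a standard real Brownian motion. In particular $\int_0^\infty y_t^2\,dt$ and $\sup_t|x_t-x_0|$ are almost surely finite. Since $F$ is harmonic, $F(Z_t)$ is a continuous local martingale with quadratic variation $Q(t)=\int_0^t|dF|^2(Z_s)\,ds$. As $|dF+\a|\ll y$, \eqref{lln} gives $Q(t)/V(t)\to1$ in probability.

Let $\tau_T$ be the first time at which $y_t=e^{-T}$. Then $\tau_T/T\to1$. The function $Q$ is increasing and $V$ is regularly varying of index $1$, so $Q(\tau_{bT})/V(T)\to b$ in probability for each $b>0$. By the Dambis--Dubins--Schwarz theorem and scaling, there are standard Brownian motions $w_T$ with
\begin{equation}\label{dds}
F(Z_{\tau_{bT}})/\sqrt{V(T)}=w_T(b)+o_P(1).
\end{equation}
By translation invariance $x=x_{\tau_T}$ is exactly uniform modulo $N\O$. The case $b=1$ of \eqref{dds} is thus the first claim.

Let $T'=(1-\delta)T$. By the strong Markov property and scaling, $x-x_{\tau_{T'}}=e^{-T'}O_P(1)$. So \eqref{lipschitz} and \eqref{tight} give $F(x,e^{-T'})=F(Z_{\tau_{T'}})+O_P(1)$. The second claim follows from \eqref{dds} with $b=1$ and $b=1-\delta$.
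\end{proof}

If $\a$ is cuspidal, then $dF$ is bounded and $Q(\tau_T)\ll\tau_T$. Since $\E\,\tau_T^k\ll_kT^k$, the Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{moments}
\E|F(x,e^{-T})|^{2k}\ll_kT^k\qquad(T\ge1).
\end{equation}

\section{Calculating the distribution}
We now prove Theorem \ref{main}. Consider the pairs $(a,d)$ modulo $Nc$ with $ad\equiv1\bmod c$. Each $a\in A_c$ occurs equally often. Each pair gives a matrix $\g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(\O)$, well defined modulo $N$. It suffices to prove the theorem for the uniform measure on the set $\Omega$ of pairs with $\g\equiv\g_0\bmod N$, uniformly in $\g_0=\left(\begin{smallmatrix}a_0&b_0\\c&d_0\end{smallmatrix}\right)\in\SL(\O)$.

Write $N\O=\fn_1\fn_2$, where all primes of $\fn_1$ divide $c$ and $\fn_2$ is prime to $c$. Put $\fq=c\fn_1$, so that $X=|\fq|\asymp|c|^2$. The set $\Omega$ is defined by $a\equiv a_0$ and $d\equiv d_0$ modulo $N$, and $ad\equiv a_0d_0$ modulo $Nc$. Reduction modulo $\fq$ identifies it with
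\begin{equation}\label{omega}
\{(a,d)\in(\O/\fq)^2\mid ad\equiv a_0d_0\bmod\fq,\ a\equiv a_0\bmod\fn_1\}.
\end{equation}
Here $a_0d_0$ is a unit modulo $\fq$. In particular
$$\#\Omega\gg|c|^2\prod_{\fp\mid c}\big(1-|\fp|^{-1}\big)\gg X/\log X.$$

The matrix $\g$ maps $(-d/c,y)$ to $(a/c,|c|^{-2}y^{-1})$, and $\g^*\a=\g_0^*\a$. With $F'=F_{\g_0^*\a}$ we get
\begin{equation}\label{split}
\modsym{a/c}{\a}=F(a/c,|c|^{-1})-F'(-d/c,|c|^{-1}).
\end{equation}
There are finitely many forms $\g_0^*\a$. They all have the same function $V$, because $\g_0$ induces an isometry of $M$.

\emph{From fractions to the torus.} Put $y_1=L^{1/3}/|c|$ and $T=\log(1/y_1)$, so that $V(T)/V(L)\to1/2$. Let $\zeta$ be uniform in the unit disc and independent of $(a,d)\in\Omega$. Put
$$z=a/c+y_1\zeta,\qquad z'=-d/c+y_1\zeta.$$
By the upper bound sieve, a disc of radius $L^{1/3}$ contains $\ll L^{2/3}\prod_{\fp\mid c}(1-|\fp|^{-1})$ elements of $\O$ prime to $c$. It is enough here to sift by the primes of norm at most $L^{1/30}$: as $c$ has $O(L)$ prime factors, the others change the product by a bounded factor. Therefore $z$ and $z'$ each have a density on $\C/N\O$ which is bounded independently of $c$.

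By \eqref{tight}, $Y(z,y_1)$ and $Y(z',y_1)$ are $O_P(1)$. The point $(a/c,|c|^{-1})$ is within distance $1+\frac13\log L$ of $(z,y_1)$. So \eqref{lipschitz} and \eqref{split} give
\begin{equation}\label{split2}
\modsym{a/c}{\a}=F(z,y_1)-F'(z',y_1)+L^{1/3}O_P(1).
\end{equation}

\emph{Removing the high frequencies.} Fix $s\in\R$ and $0<\delta<1$. Put
$$\Phi(x)=\exp\frac{isF(x,y_1)}{\sqrt{V(L)}},\qquad\Phi'(x)=\exp\frac{-isF'(x,y_1)}{\sqrt{V(L)}}.$$
By Lemma \ref{half} the means of both functions tend to $e^{-s^2/4}$. Let $\phi,\phi'$ be their Fej\'er means of order $D=\lfloor|c|^{1-\delta/2}\rfloor$ on $\C/N\O$. These are bounded by $1$ and have the same means as $\Phi,\Phi'$.

Put $y_2=y_1^{1-\delta}$. Since $Dy_2\to\infty$, the Fej\'er kernel has mass $1-o(1)$ on $\{|h|\le y_2\}$. For such $h$ and uniform $x$ we join $(x,y_1)$ to $(x+h,y_1)$ by going up to height $y_2$, across, and down again. The horizontal step changes $F$ by $O_P(1)$, by \eqref{lipschitz} and \eqref{tight}. The vertical steps are covered by the second part of Lemma \ref{half}. Hence
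$$\norm{\Phi-\phi}_{L^1}\ll|s|\sqrt\delta+o(1),$$
and likewise for $\Phi'$. Bernstein's inequality gives $\phi(z)-\phi(a/c)\ll Dy_1=o(1)$, and the same holds for $\phi'$. Using \eqref{split2} and the bounded densities, we obtain
\begin{equation}\label{char}
\E_\Omega\exp\frac{is\modsym{a/c}{\a}}{\sqrt{V(L)}}=\E_\Omega\,\phi(a/c)\phi'(-d/c)+O(|s|\sqrt\delta)+o(1).
\end{equation}

\emph{Independence of the two halves.} Lift $a,d\in\O/\fq$ to $\O/Nc\O$ by requiring $a\equiv a_0$ and $d\equiv d_0$ modulo $\fn_2$. Define
$$f(a)=\phi(a/c)\,1_{a\equiv a_0\bmod\fn_1},\qquad g(d)=\phi'(-d/c).$$
The lifts and the indicator function are compatible with translation by $N\O$. Under $a\mapsto a+Nh$, the Fourier term of $\phi$ with index $j\in\Z^2$ is multiplied by a character of $h$ whose frequency has size $\asymp|j|/|c|$. Since $|j|\ll D$, all frequencies of $f$ satisfy $\norm{N\xi}\le X^{-\delta/5}$ for large $c$, and $N\xi=0$ arises only from $j=0$. The same is true of $g$.

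We apply Theorem \ref{inverses} with $\e=\delta/5$, $\theta=1/2$ and $\omega=(a_0d_0)^{-1}$. In view of \eqref{omega} it gives
$$\E_\Omega\,\phi(a/c)\phi'(-d/c)=\widehat\phi(0)\widehat{\phi'}(0)+O\big(e^{-\sqrt{\log X}}\log X\big)=e^{-s^2/2}+o(1).$$
We insert this in \eqref{char}, let $|c|\to\infty$, and then let $\delta\to0$. The characteristic functions converge to $e^{-s^2/2}$, which proves the Gaussian law.

If $\a$ is cuspidal, the error in \eqref{split2} is $O(\log L)$ for every pair, as $dF$ and $dF'$ are bounded. By \eqref{moments} and the bounded densities, each moment of $\modsym{a/c}{\a}/\sqrt L$ is then bounded. The moments therefore converge, and the proof of Theorem \ref{main} is complete.

\begin{remark}
Suppose that the class comes from a homomorphism $\psi:\SL(\O)\to\R$, and let $\ell:\C\to\R$ be the linear extension of $b\mapsto\psi(u^+(b))$. Comparing a primitive of $\a$ at the two ends of the geodesic gives
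$$\modsym{a/c}{\a}=\ell\Big(\frac{a+d}c\Big)-\psi\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
For Sczech's complex-valued homomorphism \cite{Sc} the right side is the elliptic Dedekind sum $D(a,c)$. So when $K\ne\Q(i),\Q(\sqrt{-3})$, Theorem \ref{main} gives the Gaussian law of \cite{BM} at each single denominator, on the scale $\sqrt{\log|c|\log\log|c|}$.
\end{remark}

\begin{remark}
The proof discards a small proportion of each geodesic around its midpoint. It therefore gives neither a local limit theorem nor equidistribution of integral symbols in residue classes at a single denominator. As far as we know, these remain open even over $\Q$; see \cite{HY}.
\end{remark}

\end{document}
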